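\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\ind{{\rm ind}}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\Sp}{{\mathbb S}}

\begin{document}

\title{Counterexamples to the Pompeiu and Schiffer conjectures in non-compact harmonic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}



\maketitle

\section{Introduction}

Harmonic spaces are the complete Riemannian manifolds whose volume density in geodesic polar coordinates is a function of the radius alone. Apart from Euclidean space, the known non-compact simply connected examples are the real hyperbolic spaces and the solvable Lie groups of Damek and Ricci \cite{DR-92}. The latter include the complex, quaternionic and octonionic hyperbolic spaces, as well as infinitely many non-symmetric spaces. By a theorem of Heber \cite{Heb-06}, this list contains all homogeneous examples.

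Peyerimhoff and Samiou \cite{PS-15} proved that a continuous function on a non-compact harmonic space $X$ is determined by its integrals over all balls, or over all spheres, of two generic radii. One radius is never enough, because suitable eigenfunctions of the Laplacian integrate to zero over all balls of that radius. The Pompeiu problem asks whether this defect singles out the balls. A bounded domain $\Omega \subset X$ has the {\em Pompeiu property} if $f=0$ is the only continuous function with $\int_{\gamma(\Omega)} f = 0$ for all isometries $\gamma$. The {\em Pompeiu conjecture} for $X$ states that every smooth domain diffeomorphic to a ball has this property, unless it is a geodesic ball.

The conjecture is tied to the first of the two overdetermined eigenvalue problems
\begin{align}
\Delta u + \mu u &= 0 \ \text{ in } \Omega, & u &= 1, \quad \nabla u = 0 \ \text{ on } \partial\Omega, \tag{N} \label{eq:N}\\
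\Delta u + \mu u &= 0 \ \text{ in } \Omega, & u &= 0, \quad |\nabla u| = 1 \ \text{ on } \partial\Omega, \tag{D} \label{eq:D}
\end{align}
where $\mu>0$. A domain for which \eqref{eq:N} is solvable fails the Pompeiu property. For the domains in question the converse holds in Euclidean space \cite{Wi-76} and in the non-compact rank one symmetric spaces \cite{BS-83}. Problem \eqref{eq:D} plays the corresponding role for integrals over $\partial \Omega$. The statements that only balls admit solutions of \eqref{eq:N} and of \eqref{eq:D} are known as the conjectures of {\em Schiffer} and of {\em Berenstein} \cite{Be-80}, respectively.

In negative curvature, Berenstein and Yang \cite{BY-82} showed that a simply connected domain in the hyperbolic plane is a disc if \eqref{eq:N} is solvable for infinitely many $\mu$. Agranovsky and Semenov \cite{AS-96} obtained stability results for balls in rank one symmetric spaces, which were regarded as evidence for Schiffer's conjecture. On round spheres there are counterexamples, due to Shklover \cite{Sh-00}, to Fall, Minlend and Weth \cite{FMW}, and to Cao-Labora and Fern\'andez \cite{CF-25}, who obtained contractible ones in a hemisphere of $S^2$. The Euclidean conjecture was disproved in 2026, in the plane by Cao-Labora and de Dios Pont \cite{CD-26} and by Colbrook and Stepaniants \cite{CS-26}. Guo \cite{Guo-26} has found convex counterexamples in the dimensions $2$ to $18$, $20$ and $21$.

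In this paper we show that {\em the conjectures of Pompeiu, Schiffer and Berenstein are false in every real hyperbolic space and in every Damek-Ricci space}. This covers all non-compact rank one symmetric spaces, in every dimension. The counterexamples are strictly convex, have real analytic boundary, and come in one-parameter families. They occur at every scale: {\em every geodesic ball, however small or large, is a limit of counterexamples} (see Theorem \ref{thm:main} and Corollary \ref{cor:pompeiu}). The eigenvalue $\mu$ can be arbitrarily close to the bottom of the spectrum of $X$. We know of no earlier counterexample in any of these spaces. Our argument needs curvature and homogeneity. It gives nothing in Euclidean space, and it does not apply to non-homogeneous harmonic spaces, should any exist.

The reason for the result is a counting argument. The $k$-th radial Neumann eigenfunction of a ball of radius $R$ solves \eqref{eq:N}. We count the Dirichlet eigenvalues below its eigenvalue, within a suitable class of functions of two variables. In Euclidean space this number is independent of $R$, by scaling. In our spaces it is asymptotic to
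$$ \frac{\pi^2 k^2}{8} \cdot \frac{\cosh R - 1}{R^2} \qquad (k \to \infty), $$
and the second factor is strictly increasing. So the number jumps in every interval of radii, once $k$ is large. We identify the jump with a change of Morse index, which forces a bifurcation whatever the multiplicities are.

Several ingredients are due to others. Bifurcation from radial solutions is the method of \cite{FMW}, \cite{EFRS-25} and \cite{CF-25}. The device of requiring one additional derivative in the radial direction, which overcomes a loss of derivatives in \eqref{eq:N}, is taken from \cite{FMW} and \cite{EFRS-25}. Separation of variables on Damek-Ricci spaces, for a somewhat larger class of functions than ours, was developed by Camporesi \cite{Ca-14}.

The paper is organised as follows. Section 2 transfers both problems to a rotationally symmetric operator on $\RR^n$. Section 3 contains the eigenvalue count. In Section 4 we reduce the problems to finding critical points of a function of finitely many variables. The main results are stated and proved in Section 5.

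\section{Biradial functions and a model operator}

Throughout, $(X,g)$ is a real hyperbolic space of dimension at least two or a Damek-Ricci space. We use the standard description in \cite{DR-92,BTV-95,ADY-96}, with the metric multiplied by $1/4$. Thus $X$ consists of the points $(V,Z,a) \in {\mathfrak v} \times {\mathfrak z} \times (0,\infty)$, where ${\mathfrak v} \oplus {\mathfrak z}$ is a Lie algebra of Heisenberg type. We put
$$ p = \dim {\mathfrak v} \ge 1, \quad q = \dim {\mathfrak z} \ge 0, \quad n = \dim X = p+q+1, \quad H = n-1+q. $$
The case $q=0$ is the real hyperbolic space. There are skew-symmetric endomorphisms $J_1,\dots,J_q$ of $\mathfrak v$ such that, with
$$ X_i = \partial_{v_i} + \tfrac12 \sum_j \langle J_j V, e_i \rangle\, \partial_{z_j}, $$
the fields $2\sqrt{a}\, X_i$, $2a\,\partial_{z_j}$, $2a\,\partial_a$ form an orthonormal frame, and
\begin{equation} \label{eq:Lap}
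\Delta = 4a \sum_i X_i^2 + 4a^2 \sum_j \partial_{z_j}^2 + 4 (a\partial_a)^2 - 2H\, a \partial_a .
\end{equation}
The space $X$ is simply connected and has non-positive curvature. The distance $r$ from $x_0 = (0,0,1)$ and the volume density $\theta$ are given by
\begin{equation} \label{eq:dist}
\cosh^2 r = \frac{(1+a+|V|^2/4)^2 + |Z|^2}{4a}, \qquad \theta(r) = \sinh^{n-1} r \, \cosh^q r.
\end{equation}
The constant $H$ is the mean curvature of the horospheres, and $H^2/4$ is the bottom of the spectrum. We call $\mu$ an eigenvalue of an operator $L$ if $Lf + \mu f = 0$ for some $f \neq 0$.

\begin{lem} \label{lem:TW}
The functions $T = \sinh^2 r$ and $W = |V|^2/(4a)$ satisfy
\begin{gather*}
|\nabla T|^2 = 4T(1+T), \quad \langle \nabla T, \nabla W \rangle = 4W(1+T), \quad |\nabla W|^2 = 4W(1+W), \\
\Delta T = 2n + (2H+4)T, \qquad \Delta W = 2p + (2H+4)W.
\end{gather*}
\end{lem}

\begin{proof}
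The formulas for $|\nabla T|^2$ and $\Delta T$ follow from $|\nabla r| = 1$ and $\Delta r = \theta'/\theta$. We have $X_i W = v_i/(2a)$, $\partial_{z_j} W = 0$ and $a \partial_a W = -W$. This gives $|\nabla W|^2$ and, by \eqref{eq:Lap}, $\Delta W$.

For the mixed term let $c = 1+a+|V|^2/4$. Since the $J_j$ are skew-symmetric, $\sum v_i X_i = \sum v_i \partial_{v_i}$. From \eqref{eq:dist} we obtain $\sum v_i X_i T = cW$ and $a \partial_a T = c/2 - (1+T)$. Hence
$$ \tfrac14 \langle \nabla T, \nabla W \rangle = \tfrac{c}{2} W - \left( \tfrac{c}{2} - (1+T) \right) W = W(1+T). $$
\end{proof}

We identify $T_{x_0}X = {\mathfrak v} \oplus ({\mathfrak z} \oplus \RR)$ isometrically with $\RR^n = \RR^p \times \RR^{q+1}$ and write $y=(y',y'')$. Let $\BB$ be the open unit ball of $\RR^n$, $\Sp$ its boundary, $\rho = |y|$, $\Delta_0$ the Euclidean Laplacian and $E = y \cdot \nabla = \rho\,\partial_\rho$.

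\begin{dfn}
A function on a subset of $\RR^n$ is called {\em biradial} if it is invariant under $O(p) \times O(q+1)$. For $t \ge 0$, the {\em model operator} $L_t$ and the associated bilinear expression $\Gamma_t$ are
$$ L_t = \Delta_0 + t\,(E^2 + HE), \qquad \Gamma_t(u,v) = \nabla u \cdot \nabla v + t\, Eu\, Ev. $$
\end{dfn}

The operator $L_t$ is elliptic and commutes with $O(n)$. With $A_t = I + t\, y \otimes y$ and $m_t = (1+t\rho^2)^{(q-1)/2}$, we have
\begin{equation} \label{eq:div}
L_t u = m_t^{-1} {\rm div} (m_t A_t \nabla u), \qquad \Gamma_t(u,v) = A_t \nabla u \cdot \nabla v.
\end{equation}
We write $\langle u,v \rangle_t = \int_\BB uv\, m_t\, dy$. In polar coordinates,
\begin{equation} \label{eq:polar}
L_t = (\rho^{-2} + t) E^2 + \left( (n-2)\rho^{-2} + tH \right) E + \rho^{-2} \Delta_\Sp .
\end{equation}

For $t > 0$ we define a real analytic diffeomorphism $\Phi_t: \RR^n \to X$ by
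$$ \Phi_t \left( t^{-1/2} \sinh (r)\, \omega \right) = \exp_{x_0}(r\omega), \qquad r \ge 0, \ \omega \in \Sp. $$
It maps $\BB$ onto the geodesic ball $B_R(x_0)$, where $t = \sinh^2 R$. The parameters $t$ and $R$ will always be related in this way.

\begin{prop} \label{prop:model}
Let $u$ be a biradial $C^2$-function on an invariant open subset of $\RR^n$, and let $\tilde u = u \circ \Phi_t^{-1}$. Then
$$ (\Delta \tilde u) \circ \Phi_t = t^{-1} L_t u, \qquad |\nabla \tilde u|^2 \circ \Phi_t = t^{-1} \Gamma_t(u,u). $$
\end{prop}

\begin{proof}
By scaling we may assume $t=1$. Clearly $T \circ \Phi_1 = |y|^2$. Lemma \ref{lem:TW} gives $\langle \nabla (W/T), \nabla T \rangle = 0$, so $W/T$ is constant along each geodesic ray $\exp_{x_0}(r\omega)$. Its limit as $r \to 0$ is $|\omega'|^2$, because $V \in {\mathfrak v} \subset T_{x_0}X$ has length $|V|/2$. Therefore $W \circ \Phi_1 = |y'|^2$.

The functions $|y|^2$ and $|y'|^2$ satisfy the five identities of Lemma \ref{lem:TW} with $\Gamma_1$ and $L_1$ in place of $\langle \nabla \cdot, \nabla \cdot \rangle$ and $\Delta$. On the dense open set where $y' \neq 0$ and $y'' \neq 0$, the function $u$ is locally a $C^2$-function of $|y|^2$ and $|y'|^2$. The chain rule proves the claim there, and continuity proves it everywhere.
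\end{proof}

\begin{rem}
If $q > 0$, the group $O(p) \times O(q+1)$ does not in general act on $X$ by isometries. Proposition \ref{prop:model} is the substitute for this symmetry.
\end{rem}

\section{Radial eigenfunctions and resonant radii}

We treat the problems \eqref{eq:N} and \eqref{eq:D} side by side. Let $k \ge 1$ and $t \ge 0$.

In {\em case (N)}, let $\kappa_k(t)$ be the $k$-th positive eigenvalue of $L_t$ on radial functions in $\BB$ with $Eu = 0$ on $\Sp$. We normalise the eigenfunction $u_t$ by $u_t = 1$ on $\Sp$, and we put
$$ \B_t w = w|_\Sp. $$

In {\em case (D)}, let $\kappa_k(t)$ be the $k$-th eigenvalue of $L_t$ on radial functions with $u=0$ on $\Sp$. We normalise the eigenfunction $u_t$ by $Eu_t = 1$ on $\Sp$, and we put
$$ \B_t w = \left( (1+t) Ew + (n-1+tH) w \right)|_\Sp. $$

In both cases $u_t$ extends to a radial solution on all of $\RR^n$. For $t>0$, a multiple of it yields a solution of the respective problem on $B_R(x_0)$, with eigenvalue $\mu_k(R) = \kappa_k(t)/t$. We will see in Section 4 that $\B_t w = 0$ is the boundary condition of the linearised problem. It is self-adjoint for $\langle \cdot,\cdot \rangle_t$, by \eqref{eq:div}.

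Up to scalars, there is exactly one biradial spherical harmonic $Y_l$ of each even degree $l$, and none of odd degree. So the biradial eigenfunctions of $L_t$ with $\B_t w = 0$ are spanned by products $f(\rho) Y_l(\omega)$. For each even $l \ge 0$ they solve a Sturm-Liouville problem with simple eigenvalues
$$ \sigma_{l,1}(t) < \sigma_{l,2}(t) < \cdots . $$
The regular solution $f = \rho^l (1 + O(\rho^2))$ depends analytically on $t$ and on the eigenvalue parameter, also near $t=0$. Hence $\kappa_k$, $\sigma_{l,j}$ and the normalised eigenfunctions are real analytic in $t \in [0,\infty)$.

\begin{dfn}
We call $t$ {\em $k$-resonant} if $\kappa_k(t) = \sigma_{l,j}(t)$ for some $(l,j)$, and we put
$$ \ind_k(t) = \# \{ (l,j) \mid \sigma_{l,j}(t) < \kappa_k(t) \}. $$
A {\em jump point} of $\ind_k$ is a $t_* > 0$ at which the two one-sided limits of $\ind_k$ differ.
\end{dfn}

\begin{lem} \label{lem:discrete}
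A resonance can only occur with $l \ge 2$. Every bounded interval contains only finitely many $k$-resonant values, and $\ind_k$ is locally constant outside them.
\end{lem}

\begin{proof}
For $l=0$, a resonance would mean $\B_t u_t = 0$, which is false in both cases.

On a bounded interval of parameters the Rayleigh quotients of the $L_t$ are uniformly comparable. So only finitely many of the analytic functions $\sigma_{l,j} - \kappa_k$ can vanish there, or be negative. It suffices to show that none of them vanishes at $t=0$.

Let $\gamma \ge 0$ be rational and $z>0$ a zero of the Bessel function $J_\gamma$. Then $J_{\gamma+1}(z) \neq 0$, and the three-term recurrence gives
$$ J_{\gamma+j}(z) = P_j(1/z)\, J_{\gamma+1}(z) \qquad (j \ge 1), $$
where $P_j$ is a polynomial of degree exactly $j-1$ with rational coefficients. By Siegel's theorem, $z$ is transcendental (\cite{Si-29}, see also \cite[\S 15.28]{Wa-44}; for half-integer $\gamma$ this follows from Lindemann's theorem).

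Let $\kappa_k(0) = z^2$ and $l \ge 2$. The regular solution of degree $l$ is a multiple of $\rho^{1-n/2} J_{l+n/2-1}(z\rho)$. In case (N) we have $J_{n/2}(z) = 0$, and a resonance means $P_{l-1}(1/z) = 0$ with $\gamma = n/2$. In case (D) we have $J_\gamma(z) = 0$ with $\gamma = n/2-1$. Here a resonance means $z J_{\gamma+l-1}(z) - (l-1) J_{\gamma+l}(z) = 0$, that is,
$$ z P_{l-1}(1/z) - (l-1) P_l(1/z) = 0. $$
The coefficient of $z^{1-l}$ in this equation is non-zero. In both cases $z$ would be algebraic, a contradiction.
\end{proof}

\begin{lem} \label{lem:weyl}
For every $R > 0$ we have
$$ \lim_{k \to \infty} \frac{\mu_k(R)}{k^2} = \frac{\pi^2}{R^2}, \qquad \lim_{k \to \infty} \frac{\ind_k(t)}{k^2} = \frac{\pi^2}{8} \cdot \frac{\cosh R - 1}{R^2}. $$
\end{lem}

\begin{proof}
In the variable $r$ with $\sinh r = \sqrt{t}\rho$, the equation $(L_t + t\mu)(fY_l) = 0$ reads
$$ f'' + \frac{\theta'}{\theta} f' + \left( \mu - \frac{l(l+n-2)}{\sinh^2 r} \right) f = 0. $$
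For $h = \sqrt{\theta} f$ it becomes
\begin{equation} \label{eq:liou}
h'' + \left( \mu - Q(r) - \frac{l(l+n-2)}{\sinh^2 r} \right) h = 0, \qquad Q = \frac{(\sqrt\theta)''}{\sqrt\theta}.
\end{equation}
Let $n_l(\mu)$ be the number of zeros of the regular solution in $(0,R)$. By the oscillation theorem, this is the number of Dirichlet eigenvalues of degree $l$ below $\mu$. It is non-increasing in $l$ and vanishes for $l \ge \sqrt{\mu} \sinh R$.

Let $\mu \to \infty$ and $l/\sqrt\mu \to \tau \ge 0$. We claim that
\begin{equation} \label{eq:wkb}
\frac{n_l(\mu)}{\sqrt\mu} \to I(\tau) := \frac1\pi \int_0^R \left( 1 - \frac{\tau^2}{\sinh^2 r} \right)_+^{1/2} dr.
\end{equation}
Fix $\delta \in (0,R)$. On $[\delta,R]$ the function $Q$ is bounded. Sturm comparison on short subintervals shows that the number of zeros in $[\delta,R)$, divided by $\sqrt\mu$, converges to the corresponding integral over $[\delta,R]$. The number of zeros in $(0,\delta)$ is at most the number of radial Dirichlet eigenvalues of $B_\delta(x_0)$ below $\mu$. Comparison of Rayleigh quotients with those of a Euclidean ball bounds this by $C(\delta \sqrt\mu + 1)$, with $C$ independent of $\delta$. Letting $\delta \to 0$ proves \eqref{eq:wkb}.

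In both cases, $\mu_k(R)$ is at least the $k$-th and at most the $(k+1)$-st radial Dirichlet eigenvalue of $B_R(x_0)$. So the first assertion follows from $I(0) = R/\pi$. Next, dominated convergence gives
$$ \frac1\mu \sum_{l \text{ even}} n_l(\mu) \to \frac12 \int_0^\infty I(\tau)\, d\tau = \frac18 \int_0^R \sinh r\, dr = \frac{\cosh R - 1}{8}. $$
In case (N), the sum at $\mu = \mu_k(R)$ equals $\ind_k(t)$. In case (D), the eigenvalues for $\B_t$ interlace with the Dirichlet eigenvalues in each degree, so the counts differ by at most one. Since the coefficients of $\B_t$ are positive, degrees $l \ge \sqrt\mu \sinh R$ still contribute nothing. The total difference is $O(\sqrt\mu)$, and the second assertion follows.
\end{proof}

\begin{prop} \label{prop:jumps}
The following holds in both cases.
\begin{enumerate}
\item Every non-empty open interval in $(0,\infty)$ contains a jump point of $\ind_k$, for all sufficiently large $k$.
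\item For every $k \ge 2$, the jump points of $\ind_k$ are unbounded. Moreover, $\mu_k(R) \to H^2/4$ as $R \to \infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:discrete}, we can choose $t_1 < t_2$ in the given interval which are not $k$-resonant for any $k$. The function $(\cosh R - 1)/R^2$ is strictly increasing. So Lemma \ref{lem:weyl} gives $\ind_k(t_1) < \ind_k(t_2)$ for large $k$, and $(t_1,t_2)$ contains a jump point.

For the second assertion, let $\lambda = 6\pi/(5R)$ and $\mu = \lambda^2 + H^2/4$. The radial eigenfunction $\varphi_\lambda$ with eigenvalue $\mu$ is the spherical average of $e^{-Hb/2} \cos(\lambda b)$, where $b$ is a Busemann function with $b(x_0)=0$ (see \cite[Section 3]{PS-15}). Since $|b| \le r$, it has no zero for $r < 5R/12$.

Now fix $l$ and let $R \to \infty$. We have $Q(r) = H^2/4 + O(e^{-2r})$. Hence, on $[R/10,R]$, the coefficient of $h$ in \eqref{eq:liou} is $\lambda^2(1+o(1))$, and $\pi/\lambda = 5R/6$. This has two consequences for large $R$. First, $\varphi_\lambda$ has at most one zero in $(0,R)$, so $\mu_k(R) \ge \mu$ for $k \ge 2$. Second, $n_l(\mu) \ge 1$, and therefore $\sigma_{l,1}(t) < t\mu \le \kappa_k(t)$. As $l$ was arbitrary, $\ind_k(t) \to \infty$, and the jump points are unbounded.

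Finally, for any fixed $\mu > H^2/4$, the number $n_0(\mu)$ tends to infinity with $R$. Together with the lower bound just proved, this gives $\mu_k(R) \to H^2/4$.
\end{proof}

\section{Perturbed balls and a reduced functional}

In this section we fix $k$, a jump point $t_*$ of $\ind_k$, and $\alpha \in (0,1)$. We write $\kappa = \kappa_k(t)$ and consider $t$ near $t_*$. All function spaces consist of biradial functions.

Let $\zeta$ be a smooth function on $[0,1]$ which vanishes near $0$ and equals $1$ near $1$. For $\eta \in C^{2,\alpha}(\Sp)$ we put
$$ \hat\eta(y) = \zeta(|y|)\, \eta(y/|y|), \qquad \Psi_\eta(y) = e^{\hat\eta(y)} y. $$
If $\eta$ is small, $\Psi_\eta$ is a diffeomorphism of $\overline\BB$ onto the closure of
$$ D_\eta = \{ \rho\, \omega \mid \omega \in \Sp, \ 0 \le \rho < e^{\eta(\omega)} \}. $$
Note that $E^j \hat\eta \in C^{2,\alpha}(\overline\BB)$ for all $j$.

We encode both the domain and the function in a single unknown $w$. Let $\A$ be the Banach algebra of all $f \in C^{\alpha}(\overline\BB)$ with $Ef \in C^\alpha(\overline\BB)$. In case (N) we define
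\begin{gather*}
\X = \{ w \in C^{2,\alpha}(\overline\BB) \mid Ew \in C^{2,\alpha}(\overline\BB), \ w|_\Sp = 0 \}, \\
\Y = \{ f \in \A \mid f|_\Sp \in C^{1,\alpha}(\Sp) \}, \qquad \eta = \frac{1+t}{\kappa}\, Ew|_\Sp.
\end{gather*}
In case (D) we define
$$ \X = C^{2,\alpha}(\overline\BB), \qquad \Y = C^\alpha(\overline\BB) \times C^{1,\alpha}(\Sp), \qquad \eta = -w|_\Sp, $$
and we identify $f \in C^\alpha(\overline\BB)$ with $(f,0) \in \Y$. All spaces carry their natural norms. In both cases, a small $w \in \X$ determines the functions
$$ U = u_t + w + \hat\eta\, Eu_t \ \text{ on } \overline\BB, \qquad u = U \circ \Psi_\eta^{-1} \ \text{ on } \overline{D_\eta}. $$

In case (N), \eqref{eq:polar} gives $(1+t)E^2u_t = -\kappa$ on $\Sp$. So $U=1$ and $EU = 0$ on $\Sp$, which means
\begin{equation} \label{eq:bdN}
u = 1, \quad \nabla u = 0 \quad \text{on } \partial D_\eta.
\end{equation}
It remains to solve $F(t,w) = 0$, where
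$$ F(t,w) = \left( (L_t + \kappa) u \right) \circ \Psi_\eta. $$
In case (D) we have $u=0$ on $\partial D_\eta$, and we put
$$ F(t,w) = \Big( \left( (L_t + \kappa) u \right) \circ \Psi_\eta, \ \Gamma_t(u,u) \circ \Psi_\eta|_\Sp - (1+t) \Big). $$
In both cases $F(t,0) = 0$.

\begin{lem} \label{lem:F}
The map $F$ is real analytic from a neighbourhood of $(t_*,0)$ in $\RR \times \X$ to $\Y$. Its derivative $D_wF(t,0)\,w$ equals $(L_t+\kappa)w$ in case (N), and $\left( (L_t+\kappa)w, \, 2\B_t w \right)$ in case (D).
\end{lem}

\begin{proof}
We can write
$$ \left( (L_t+\kappa)u \right) \circ \Psi_\eta = \sum a^{ij} \partial_i \partial_j U + \sum b^i \partial_i U + \kappa U. $$
The coefficients are obtained from $t$, $y$ and $\hat\eta$ and its derivatives by sums, products, exponentials and inversion of functions close to $1$. The $a^{ij}$ contain derivatives of $\hat\eta$ of order at most one, and the $b^i$ of order at most two. The boundary term in case (D) has the same structure and contains only first derivatives. This proves analyticity in case (D).

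In case (N), the relation $E\partial_i = \partial_i E - \partial_i$ shows that all derivatives of $U$ and $\hat\eta$ of order at most two lie in $\A$. So $F$ is analytic with values in $\A$. On $\Sp$ we have $U=1$ and $\nabla U = 0$, hence $\partial_i \partial_j U = y_i y_j E^2U$ and
$$ F(t,w)|_\Sp = \Big( \sum a^{ij} y_i y_j \Big) E^2 U + \kappa. $$
Both factors lie in $C^{1,\alpha}(\Sp)$ and depend analytically on $(t,w)$. So $F$ is analytic with values in $\Y$.

To compute the derivative, observe that $u_t \circ \Psi_\eta = u_t + \hat\eta\, Eu_t + O(\|w\|^2)$ in $C^{2,\alpha}$. Therefore
$$ (u - u_t) \circ \Psi_\eta = w + O(\|w\|^2). $$
Since $(L_t+\kappa)u_t = 0$ on $\RR^n$, the interior part of $F$ has derivative $(L_t+\kappa)w$. In case (D), the boundary part has derivative
$$ 2\Gamma_t(u_t,w) + \eta\, E\, \Gamma_t(u_t,u_t). $$
Here $\Gamma_t(u_t,u_t) = (\rho^{-2}+t)(Eu_t)^2$, and \eqref{eq:polar} gives $(1+t)E^2u_t = -(n-2+tH)$ on $\Sp$. So $E\,\Gamma_t(u_t,u_t) = -2(n-1+tH)$ on $\Sp$. With $\eta = -w$, the derivative is $2\B_t w$.
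\end{proof}

The next lemma shows that the spaces of case (N) fit together.

\begin{lem} \label{lem:reg}
In case (N), let $w \in C^{2,\alpha}(\overline\BB)$ satisfy $w|_\Sp = 0$ and $(L_t+\kappa)w = f \in \Y$. Then $w \in \X$.
\end{lem}

\begin{proof}
Let $z = Ew \in C^{1,\alpha}(\overline\BB)$. From $\Delta_0 E = E\Delta_0 + 2\Delta_0$ we obtain, in the sense of distributions,
$$ L_t z = Ef - \kappa z + 2\Delta_0 w \in C^\alpha(\overline\BB). $$
In particular $z \in C^2(\BB)$. Since $w$ vanishes on $\Sp$, formula \eqref{eq:polar} gives
$$ (1+t) Ez = f - (n-2+tH)z \quad \text{on } \Sp, $$
so $Ez|_\Sp \in C^{1,\alpha}(\Sp)$. By \cite[Theorem 6.31]{GT-01}, there is $\tilde z \in C^{2,\alpha}(\overline\BB)$ with $L_t \tilde z = L_t z$ in $\BB$ and $E\tilde z + \tilde z = Ez + z$ on $\Sp$. The maximum principle gives $z = \tilde z$.
\end{proof}

Let $\sigma_1(t),\dots,\sigma_M(t)$ be those eigenvalues $\sigma_{l,j}(t)$ which equal $\kappa$ at $t = t_*$. Let $\psi_1(t),\dots,\psi_M(t)$ be corresponding eigenfunctions, orthonormal for $\langle \cdot,\cdot \rangle_t$ and analytic in $t$. By Lemma \ref{lem:discrete}, and since the eigenvalues of each degree are simple, they have distinct degrees $l \ge 2$.

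We consider the following system for $(w,\beta) \in \X \times \RR^M$, with parameters $t$ and $\xi \in \RR^M$:
\begin{equation} \label{eq:LS}
F(t,w) = \sum_{j=1}^M \beta_j \psi_j(t), \qquad \langle w, \psi_i(t) \rangle_t = \xi_i \quad (1 \le i \le M).
\end{equation}
Its linearisation in $(w,\beta)$ at $t=t_*$, $w=0$ is a bijection from $\X \times \RR^M$ to $\Y \times \RR^M$. This follows from Lemma \ref{lem:F} and the Fredholm alternative in H\"older spaces for the self-adjoint boundary value problem $(L_t+\kappa,\B_t)$, combined in case (N) with Lemma \ref{lem:reg}. The implicit function theorem provides analytic solutions $w(t,\xi)$ and $\beta(t,\xi)$ near $(t_*,0)$, which vanish for $\xi = 0$. Differentiating \eqref{eq:LS} at $\xi=0$, we find
\begin{equation} \label{eq:firstorder}
\partial_{\xi_i} w(t,0) = \psi_i(t), \qquad \partial_{\xi_i} \beta_j(t,0) = (\kappa - \sigma_i(t))\, \delta_{ij}.
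\end{equation}

We now show that the remaining equation $\beta = 0$ is variational. Let $\eta$ and $u$ be determined by $w(t,\xi)$, and define the {\em reduced functional}
$$ G(t,\xi) = \int_{D_\eta} \left( \Gamma_t(u,u) - \kappa u^2 + c \right) m_t\, dy, $$
where $c = \kappa$ in case (N) and $c = 1+t$ in case (D). Pulling the integral back to $\BB$ shows that $G$ is analytic.

\begin{prop} \label{prop:gradient}
Near $(t_*,0)$, we have $\nabla_\xi G(t,\xi) = 0$ if and only if $\beta(t,\xi) = 0$. The Hessian of $G(t,\cdot)$ at $\xi=0$ is diagonal, with entries $2(\sigma_i(t) - \kappa)$.
\end{prop}

\begin{proof}
Let $\dot u_i$ be the derivative of $u$ with respect to $\xi_i$ at a fixed point of $D_\eta$. Let $v_i = (\partial_{\xi_i} \Psi_\eta) \circ \Psi_\eta^{-1}$, and let $\nu$ be the Euclidean outer unit normal of $D_\eta$. Differentiating the integral and using \eqref{eq:div}, we obtain
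\begin{multline*}
\partial_{\xi_i} G = -2 \int_{D_\eta} \dot u_i\, (L_t+\kappa)u\; m_t\, dy \\
+ \int_{\partial D_\eta} \Big( 2 \dot u_i\, A_t \nabla u \cdot \nu + \left( \Gamma_t(u,u) - \kappa u^2 + c \right) v_i \cdot \nu \Big) m_t\, dS.
\end{multline*}
In case (N) the boundary integrand vanishes by \eqref{eq:bdN}. In case (D), we have $u=0$ and hence $\dot u_i = -v_i \cdot \nabla u$ on the boundary. There the integrand is $(c - \Gamma_t(u,u))\,(v_i \cdot \nu)\, m_t$, which vanishes by the boundary component of \eqref{eq:LS}. The interior component of \eqref{eq:LS} now gives
$$ \partial_{\xi_i} G = -2 \sum_j C_{ij} \beta_j, \qquad C_{ij}(t,\xi) = \int_{D_\eta} \dot u_i \; (\psi_j \circ \Psi_\eta^{-1})\; m_t\, dy. $$
The matrix $C$ is continuous in $(t,\xi)$. At $\xi=0$ we have $\dot u_i = \partial_{\xi_i} w = \psi_i$, so $C(t,0)$ is the identity. Both assertions follow, the second by \eqref{eq:firstorder}.
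\end{proof}

\begin{prop} \label{prop:arc}
There is a real analytic arc $[0,1) \ni s \mapsto (t(s),w(s)) \in \RR \times \X$, starting at $(t_*,0)$, along which $F = 0$. For $s>0$, the associated function $\eta$ is not constant.
\end{prop}

\begin{proof}
For $t \neq t_*$ close to $t_*$, the origin is a non-degenerate critical point of $G(t,\cdot)$, by Lemma \ref{lem:discrete} and Proposition \ref{prop:gradient}. Its Morse index is $\#\{ i \mid \sigma_i(t) < \kappa \}$, which differs from $\ind_k(t)$ by a constant. As $t_*$ is a jump point, the Morse indices on the two sides of $t_*$ are different.

Suppose that the origin were the only critical point of $G(t,\cdot)$ in a fixed ball, for all $t$ near $t_*$. Then its critical groups would be independent of $t$ (see \cite[Chapter 8]{MW-89}). This is impossible, because a non-degenerate critical point has a non-zero critical group only in the degree of its Morse index. So $(t_*,0)$ lies in the closure of the semianalytic set
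$$ \{ (t,\xi) \mid \beta(t,\xi) = 0, \ \xi \neq 0 \}. $$
The curve selection lemma \cite{Lo-65} gives an analytic arc $(t(s),\xi(s))$ starting at $(t_*,0)$ and lying in this set for $s>0$. We put $w(s) = w(t(s),\xi(s))$.

By \eqref{eq:firstorder} we have $w = \sum \xi_i \psi_i(t) + O(|\xi|^2)$. In case (N) the boundary values of $E\psi_i$, and in case (D) those of $\psi_i$, are non-zero spherical harmonics, since $\psi_i$ cannot have vanishing Cauchy data. Their degrees are distinct and at least two. So the component of $\eta$ orthogonal to the constants has norm at least $c_0|\xi|$, with $c_0>0$, for small $\xi$. After shortening the arc, $\eta$ is not constant for $s>0$.
\end{proof}

\section{Overdetermined problems and the Pompeiu property}

We can now prove the results announced in the Introduction. For a positive function $h$ on the unit sphere of $T_{x_0}X$ we write
$$ \Omega(h) = \{ \exp_{x_0}(r\omega) \mid |\omega| = 1, \ 0 \le r < h(\omega) \}. $$

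\begin{thm} \label{thm:main}
Let $X$ be a real hyperbolic space of dimension at least two or a Damek-Ricci space, and consider either of the problems \eqref{eq:N} and \eqref{eq:D}. There is a dense set of radii $R \in (0,\infty)$ with the following property. There are real analytic maps $[0,1) \ni s \mapsto h_s \in C^{2,\alpha}(\Sp)$ and $s \mapsto \mu(s) > H^2/4$, with $h_0 \equiv R$, such that for every $s>0$:
\begin{enumerate}
\item the problem has a solution on $\Omega(h_s)$ with eigenvalue $\mu(s)$;
\item $\Omega(h_s)$ is strictly convex and diffeomorphic to a ball, and its boundary is real analytic;
\item $\Omega(h_s)$ is not a geodesic ball.
\end{enumerate}
For every $k \ge 2$, there are arbitrarily large such radii with $\mu(0) = \mu_k(R)$. In particular, the eigenvalue can be arbitrarily close to $H^2/4$.
\end{thm}

\begin{proof}
Let $t_* = \sinh^2 R$ be a jump point of some $\ind_k$. By Proposition \ref{prop:jumps}, it suffices to construct the family for such $R$, with $\mu(0) = \mu_k(R)$. We take the arc of Proposition \ref{prop:arc}, with its functions $\eta_s$ and $u_s$, and define
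$$ \sinh h_s = \sqrt{t(s)}\; e^{\eta_s}, \qquad \mu(s) = \kappa_k(t(s))/t(s). $$
We have $\mu(s) > H^2/4$, because $\mu(s)$ is at least the first Dirichlet eigenvalue of a ball. Moreover, $\Omega(h_s) = \Phi_{t(s)}(D_{\eta_s})$. By Proposition \ref{prop:model}, the function $u_s \circ \Phi_{t(s)}^{-1}$ solves \eqref{eq:N} in case (N), and a constant multiple of it solves \eqref{eq:D} in case (D). This proves the first statement.

Since $X$ has non-positive curvature, the sphere $\partial B_R(x_0)$ has positive definite second fundamental form. The same holds for $\partial\Omega(h_s)$ once we shorten the arc, and then $\Omega(h_s)$ is strictly convex. The metric is analytic, the boundary is $C^{2,\alpha}$, and the solution $u$ is $C^{2,\alpha}$ up to the boundary. In case (N), $u-1$ has vanishing Cauchy data and $\Delta u = -\mu \neq 0$ on the boundary. In case (D), $u = 0$ and $|\nabla u| = 1$ there. In both situations the boundary is real analytic by the free boundary theorems of Kinderlehrer and Nirenberg \cite{KN-77}.

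Finally, suppose that $\Omega(h_s)$ is a ball $B_{R'}(x)$, and let $d = d(x_0,x)$. If $d>0$, then $h_s$ takes the values $R'+d$ and $R'-d$ in the two opposite directions of the geodesic through $x_0$ and $x$. But $h_s$ is biradial, and hence even. So $x = x_0$ and $h_s$ is constant. For $s>0$ this contradicts Proposition \ref{prop:arc}.
\end{proof}

\begin{rem}
The difference between circumradius and inradius of $\Omega(h_s)$ is continuous in $s$ and vanishes only for $s=0$. So each family contains a continuum of pairwise non-congruent domains.
\end{rem}

\begin{cor} \label{cor:pompeiu}
Let $X$ be a non-flat, non-compact, simply connected homogeneous harmonic space. Then every geodesic ball in $X$ is a $C^{2,\alpha}$-limit of strictly convex domains $\Omega$ with real analytic boundary, which are not geodesic balls and have the following property: there is a non-zero real analytic function $f$ on $X$ with
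$$ \int_{\gamma(\Omega)} f = 0 \qquad \text{for all isometries } \gamma. $$
In particular, the Pompeiu conjecture fails in $X$. The same statement holds with integrals over $\gamma(\partial\Omega)$ in place of $\gamma(\Omega)$.
\end{cor}

\begin{proof}
By \cite{Heb-06}, $X$ is homothetic to one of the spaces in Theorem \ref{thm:main}, and we may assume that the ball is centred at $x_0$. As the radii in that theorem are dense, the ball is a limit of domains $\Omega = \Omega(h_s)$ with $s>0$, for either problem.

Let $u$ be the solution on $\Omega$, with eigenvalue $\mu$, and let $f = \varphi_\lambda$ be the radial eigenfunction on $X$ with $\lambda^2 + H^2/4 = \mu$. For every isometry $\gamma$, the function $\phi = f \circ \gamma$ has the same eigenvalue. Green's formula gives
$$ \int_{\partial\Omega} \left( u\, \partial_\nu \phi - \phi\, \partial_\nu u \right) = 0, $$
where $\nu$ now denotes the outer unit normal in $X$. If $u$ solves \eqref{eq:N}, this says
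$$ 0 = \int_{\partial\Omega} \partial_\nu \phi = \int_\Omega \Delta\phi = -\mu \int_{\gamma(\Omega)} f. $$
If $u$ solves \eqref{eq:D}, then $\partial_\nu u$ is a non-zero constant on the connected hypersurface $\partial\Omega$, and we obtain $\int_{\gamma(\partial\Omega)} f = 0$.
\end{proof}

\end{document}
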